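\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{note}{Note}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ep}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\bC}{\overline{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\id}{id}

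\begin{document}

\title[Reduction of fusion categories]{Reduction of fusion categories modulo an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every fusion category of characteristic zero has, at every prime,
a flat integral model whose reduction is a finite tensor category. Braided,
spherical and ribbon structures can be preserved. Brauer's passage from ordinary
to modular representations therefore extends from finite groups to all fusion
categories. In particular it applies to the categories built from
Birman-Murakami-Wenzl algebras, at the primes where their idempotents have poles.
It also follows that every semisimple Hopf algebra has, after a twist, a
quasi-Hopf order at any given prime.
\end{abstract}

\maketitle

\section*{Introduction}

Fusion categories of types B, C and D are obtained from the
Birman-Murakami-Wenzl (BMW) algebras at roots of unity \cite{TW,BB2}. Their simple
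objects are given by minimal idempotents, for which Beliakova and Blanchet found
skein formulas \cite{BB1}. The denominators in these formulas are quantum integers
and quantum dimensions, and the last section of \cite{BB1} lists what has to be
inverted. Such denominators are also a basic difficulty in the integral theory of
quantum invariants \cite{MW,BCL}. We ask what becomes of the category modulo a prime
which divides them.

For the representations of a finite group, the answer is Brauer's modular theory.
For a general fusion category, semisimple reductions exist at almost all primes. They
were studied by Etingof and Gelaki \cite{EG}, and they cannot exist at a prime
dividing a quantum dimension. The closest earlier work on the remaining primes is
that of Benson, Etingof and Ostrik \cite{BEO}. They constructed the categories
$\mathrm{Ver}_{p^n}$, found independently by Coulembier \cite{Co}, and showed that
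these are reductions of fusion categories of type $\mathfrak{sl}_2$. Extensions of
the construction appear in \cite{STWZ,Ne}. All of them use detailed knowledge of
tilting modules. In the opposite direction, Cuadra and Meir \cite{CM} found
semisimple Hopf algebras with no Hopf order over any number ring. We know of no
earlier existence result covering all fusion categories.

We establish the following.
\begin{itemize}
\item Every fusion category $C$ has, at every prime, a flat model whose reduction
$\bC$ is a finite tensor category (Theorem \ref{main}). The model can be chosen
braided, spherical or ribbon when $C$ is.
\item The categories $C$ and $\bC$ are related by a decomposition matrix and
Brauer reciprocity, and have the same Frobenius-Perron dimension. A spherical fusion
category has a semisimple reduction at each prime not dividing its global dimension.
Every semisimple Hopf algebra is twist equivalent to a quasi-Hopf algebra with an
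order at the given prime.
\item When $s^2$ has order a power of $p$, the BMW fusion categories reduce to finite
\emph{symmetric} tensor categories of characteristic $p$, with no condition relating
$p$ to the rank.
\end{itemize}

The main task is to produce projective objects. Sections \ref{braid} and \ref{orders}
construct an integral form of $C$ in which the projections onto the unit object have
a common denominator. Section \ref{maximal} shows that a maximal such form has a
tensor ideal which is, up to arbitrarily small valuations, contained in all others.
In Section \ref{cover} we extract from this ideal a projective cover of the unit,
and Section \ref{construction} builds the model from it.

Several ideas are borrowed. Non-abelian Hodge theory was applied to braided fusion
categories by Godfard \cite{Go}; we use its $p$-adic counterpart. The invariant theory
of associators goes back to Hagge and Titsworth \cite{HT}. Splitting objects come from
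\cite{BEO,Co}. The averaging in Proposition \ref{split} is a variant of an argument
of Kildetoft, Mackaay, Mazorchuk and Zimmermann \cite{KMMZ}; see also \cite{CST}.

\medskip
{\bf Conventions.} We use the terminology of \cite{EGNO}. A fusion category over
$\mathbb{C}$, with its braiding or spherical structure, is defined over a number
field \cite{ENO}, so we work over $\Qb$. We fix a prime $p$ and an extension $v$ of the
$p$-adic valuation to $\Qb$. Its valuation ring is $R$, and $|x|=p^{-v(x)}$. Morphisms are
composed from right to left, and $f\ot Y$ means $f\ot\id_Y$. For an object $Y$,
we put $V(Y)=\Hom(\one,Y)$ and let $\Pi_Y$ be the projection onto the
$\one$-isotypic part of $Y$. We write $\FP$ for Frobenius-Perron dimensions. Simple
objects have $\FP\geq1$. Together with the Cauchy-Schwarz inequality, this gives
\begin{equation}\label{fp}
\dim\Hom(Y,Z)\leq\FP(Y)\FP(Z),\qquad \dim\End(Z)\geq\FP(Z)^2/\FP(C).
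\end{equation}

\section{Models of fusion categories}\label{models}

\subsection{The main theorem.}
Let $K$ be an algebraically closed valued field of characteristic zero, with valuation
ring $\cO$ and maximal ideal $\m$. A bar denotes reduction modulo $\m$. Let $\Gamma$
be an $\cO$-algebra which is free of finite rank. Its finitely presented modules form an
abelian category $\Gamma$-mod. Those which are free over $\cO$ are called \emph{lattices}.

A \emph{model} over $\cO$ of a fusion category $C$ over $K$ consists of such an algebra
$\Gamma$, an $\cO$-bilinear monoidal structure on $\Gamma$-mod which is right exact in each
variable, and a monoidal equivalence $(K\ot_\cO\Gamma)\text{-mod}\simeq C$. We require that
\begin{itemize}
\item the lattices form a rigid monoidal subcategory;
\item $\bC=\bG$-mod, with the induced product, is a finite tensor category. That is, it is
rigid and its unit is simple.
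\end{itemize}

\begin{thm}\label{main}
Every fusion category $C$ over $\Qb$ has a model over $R$. If $C$ is braided, spherical or
ribbon, the model can be chosen so that this structure restricts to the lattices and passes to
$\bC$.
\end{thm}

\begin{note}
A model is given by finitely many algebraic numbers, so it is defined over the local ring of a
number field. It is not unique: for $\mathrm{Rep}(\mathbb{Z}/p)$ one can use either of the
group schemes $\mathbb{Z}/p$ and $\mu_p$.
\end{note}

The axioms reduce to finitely many conditions. Let $G$ be the regular $\Gamma$-module.

\begin{lem}\label{criterion}
An algebra $\Gamma$, a right exact monoidal structure and an equivalence as above form a model
provided that:

i) $\one$ is a lattice, $G\ot G$ is projective, and $G$ has left and right duals which are lattices;

ii) $\overline{\one}$ is simple;

iii) $G\ot S$ and $S\ot G$ are projective over $\bG$ for every simple $\bG$-module $S$.
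\end{lem}

\begin{proof}
The functors $G\ot-$ and $-\ot G$ are exact, because they have adjoints on both sides. They are
faithful, because $\one$ is a quotient of some $G^N$. By induction on the length,
$G\ot T$ and $T\ot G$ are projective over $\bG$ for every $T\in\bC$.

Let $M$ be a lattice. Then $G\ot M$ is torsion free and has projective reduction, so it is
projective. Thus $G\ot M\ot-$ is exact, and hence so is $M\ot-$. The same holds for $-\ot M$. In
particular, a product of lattices is a lattice.

Write $M$ as the cokernel of a map $f:Q_1\to Q_0$ of free modules, and put $M^*=\ker f^*$. Since
$M\ot-$ is exact, the map $\one\to Q_0\ot Q_0^*\to M\ot Q_0^*$ lands in $M\ot M^*$. The evaluation
$M^*\ot Q_0\to\one$ factors through $M^*\ot M$. The two duality identities follow from those for
$Q_0$, after composing with $Q_0\to M$ and $M^*\to Q_0^*$. The other dual is constructed in the
same way. The same reasoning applies to any $T\in\bC$.
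\end{proof}

\subsection{A larger field.}\label{field}
A right exact product is determined by the lattice $G\ot G$ with its right action of
$\Gamma\ot_\cO\Gamma$, and a natural transformation between right exact functors by its value on $G$.
So the data in Lemma \ref{criterion} are finitely many structure constants and matrices. Once the ranks
are fixed, their existence is a first order sentence about valued fields, with parameters in $\Qb$. This
remains true with a braiding or a spherical structure. By Robinson's theorem \cite{Ro}, the theory of
algebraically closed non-trivially valued fields is model complete. It is therefore enough to construct the
data over an extension of $\Qb$.

In Sections \ref{orders}--\ref{construction}, $K$ is the field of bounded sequences in $\Qb$ modulo those
tending to $0$ along a fixed non-principal ultrafilter. It is algebraically closed, and
$|K^\times|=\mathbb{R}_{>0}$. A diagonal argument gives the usual saturation property.
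\begin{itemize}
\item[(S)] Let $f_1,f_2,\dots$ be polynomials over $K$ in countably many variables, each variable being one
of the $f_j$, and let $r_j\geq0$. Suppose that for every $n$ the inequalities $|f_j|\leq r_j+1/n$,
$j\leq n$, have a solution. Then the inequalities $|f_j|\leq r_j$, $j\geq1$, have a solution.
\end{itemize}
In particular $K$ is spherically complete. So in a finite dimensional ultrametric normed space, every orthonormal
family extends to an orthonormal basis. A bounded submodule $N$ of such a space is finitely generated if and only
if it is \emph{closed}, in the sense that $N=\bigcap_{|t|>1}tN$.

A chain of cosets of finitely generated submodules has a common point. Indeed, the ranks stabilize along the chain.
The submodules are then distinguished by their real valued indices, so there is a countable cofinal subchain, to
which (S) applies.

\section{Braid group representations}\label{braid}

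Let $B$ be a modular category over $\Qb$, with simple objects $X_i$, $i\in I$, and quantum dimensions $d_i$.
The next section starts from the following fact.

\begin{pro}\label{links}
The invariant of any framed link in $S^3$, colored by simple objects of $B$, lies in $R$.
\end{pro}

The proof uses the theory of Gromov and Schoen \cite{GS} and Eyssidieux \cite{Ey}. For the quasi-projective
form stated here, see \cite[Section 10]{BBT}, in particular Proposition 10.37, and \cite[Theorems A--C]{DM}.

Let $E$ be a finite extension of $\mathbb{Q}_p$ and $U$ a smooth connected complex quasi-projective variety. Let $\cL$
be a semisimple $E$-local system on $U$ with quasi-unipotent monodromy at infinity. Then $\cL$ carries a pluriharmonic norm
of finite energy. Near a general point this norm has a flat orthogonal basis $(e_j)$, and the forms
$\omega_j=\partial\log\|e_j\|$ are holomorphic.

\begin{thm}\label{harmonic}
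For $m\geq1$, the sum $s_m(\cL)=\sum_j\omega_j^m$ extends to a symmetric differential on $U$ with logarithmic poles at
infinity. It depends only on $\cL$. It is additive under direct sums, and commutes with pull-back along morphisms for which
the pull-back of $\cL$ is again semisimple. If all $\omega_j$ vanish, then $\cL$ has bounded monodromy.
\end{thm}

\begin{proof}[Proof of Proposition \ref{links}]
Let $E$ be the completion at $v$ of a number field over which $B$ is defined. For objects $Y_0,\dots,Y_n$, the pure braid
group acts on $\Hom(\bigoplus_iX_i,Y_0\ot\dots\ot Y_n)$. This defines a local system $\cL(Y_0,\dots,Y_n)$ on the space of
distinct points $z_0,\dots,z_n\in\mathbb{C}$. It is semisimple \cite[Theorem 1.1]{Go}. Its local monodromies are products of
commuting full twists, which have finite order by Vafa's theorem \cite[Section 3.1]{BK}.

Fix $Y_0$ and $m\geq1$, and let $\phi(Y_1,\dots,Y_n)$ be the function obtained by evaluating $s_m(\cL(Y_0,\dots,Y_n))$ on
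$\partial/\partial z_0$. The affine group is connected, so it preserves $s_m$. Hence $\phi$ is a homogeneous rational function
of degree $m$ in the variables $u_j=1/(z_j-z_0)$. The field $\partial/\partial z_0$ is tangent to the divisors $z_j=\infty$
and $z_j=z_l$, for $j,l\geq1$. So $\phi$ has no pole along $u_j=0$ or $u_j=u_l$, and it is a polynomial.

The polynomial $\phi$ is additive in each $Y_j$, and invariant under simultaneous permutations of the $Y_j$ and $u_j$. If $Y_1=\one$, it
does not depend on $u_1$. Moreover
\begin{equation}\label{fuse}
\phi(Y_1,Y_2,Y_3,\dots,Y_n)|_{u_1=u_2}=\phi(Y_1\ot Y_2,Y_3,\dots,Y_n).
\end{equation}
To see this, put $z_1=z_2+w^r$, where $r$ is the order of the double braiding of $Y_1$ and $Y_2$. The pulled back local system extends
across $w=0$. Its restriction to $w=0$ is given by cabling, so it is $\cL(Y_0,Y_1\ot Y_2,\dots,Y_n)$. Now apply Theorem \ref{harmonic}.

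Extend $\phi$ multilinearly to the real Grothendieck ring, and consider the idempotent $e=\FP(B)^{-1}\sum_i\FP(X_i)[X_i]$. By (\ref{fuse}),
the polynomial $\phi(1-e,e,\dots,e)$ is divisible by $\prod_{j=2}^n(u_1-u_j)$. It therefore vanishes when $n>m+1$. In that case
$\phi(e,\dots,e)=\phi(1,e,\dots,e)$ is independent of $u_1$, and by symmetry of every $u_j$. Being homogeneous of positive degree, it is zero. By
(\ref{fuse}), $\phi(e,\dots,e)=0$ for all $n$.

At a general point, consider the numbers $\omega_j(\partial/\partial z_0)$ for all choices of simple $Y_1,\dots,Y_n$. We have shown that a fixed
positive combination of their $m$th powers vanishes for every $m\geq1$. By the Vandermonde determinant they are all zero. Any of the points can
play the role of $z_0$, so all $\omega_j$ vanish and the pure braid groups act with bounded image.

The invariant of the closure of a colored braid $\beta$ is, up to a root of unity, a sum of eigenvalues of $\beta$ multiplied by dimensions $d_i$.
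The eigenvalues lie in $R$ because a power of $\beta$ is pure. The $d_i$ are algebraic integers.
\end{proof}

\section{Orders in fusion categories}\label{orders}

From now on, scalars are extended to the field $K$ of \ref{field}. An \emph{order} in $C$ is an additive $\cO$-linear rigid monoidal category $\cA$
with a faithful monoidal functor to $C$, omitted from the notation, such that:
\begin{itemize}
\item $\cA(\one,\one)=\cO$, and $\cA(Y,Z)$ spans $\Hom(Y,Z)$ for all $Y,Z\in\cA$;
\item some object $X\in\cA$ contains all simple objects of $C$.
\end{itemize}
The module $\cA(\one,Y)$ pairs into $\cO$ with a spanning subset of the dual space $\Hom(Y,\one)$, so it is bounded. By duality all $\cA(Y,Z)$ are
bounded. Hence \emph{the eigenvalues of an endomorphism in an order lie in $\cO$}.

\begin{pro}\label{order}
There exist an order $\cA$ in $C$, with countably many objects, and a scalar $c_0\neq0$ such that:

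a) every object of $\cA$ has a half-braiding in $C$ whose values on objects of $\cA$ are isomorphisms of $\cA$;

b) $c_0\Pi_Y\in\cA(Y,Y)$ for every $Y\in\cA$.

\noindent If $C$ is braided, spherical or ribbon, $\cA$ can be chosen to contain the corresponding structure isomorphisms.
\end{pro}

By a), a morphism to or from $\one$ can be moved across any strand of a diagram in $\cA$. The proof needs two lemmas. The first is a form of Seshadri's
geometric reductivity \cite{Se}.

\begin{lem}\label{git}
Let $\xi_1,\dots,\xi_r$ be mixed tensors on based vector spaces $V_1,\dots,V_q$. Suppose that every complete contraction of a tensor product of copies of the
$\xi_i$ lies in $\cO$. Then there is $g\in\cG=\prod GL(V_j)$ such that all $g\xi_i$ have coordinates in $\cO$.
\end{lem}

\begin{proof}
Put $\xi=(\xi_1,\dots,\xi_r)$. Let $S\subset K[\cG]$ be the $\cO$-algebra generated by the coordinates of $g\mapsto g\xi$. We claim that $1\notin\m S$. Granting
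this, some valuation ring of $K(\cG)$ contains $S$ and dominates $\cO$. The problem then has a solution in an extension of $K$, and so in $K$ by model completeness.

Let $\int:K[\cG]\to K$ be the invariant functional with $\int1=1$. On $GL_m$, the integral of $x^a\det^{-N}$ vanishes unless the monomial $x^a=\prod x_{ij}^{a_{ij}}$ has
degree $mN$. In that case it equals $\Omega^Nx^a/\Omega^N\det^N$, where $\Omega=\det(\partial/\partial x_{ij})$ is Cayley's operator. The numerator is a multiple of
$\prod a_{ij}!$, and the denominator is $\prod_{j=0}^{m-1}(N+j)!/j!$. Since $v(k!)=k/(p-1)+O(\log(k+2))$, the absolute value of the integral is bounded by a polynomial in $N$.

Suppose that $t^{-1}\in S$ with $t\in\m$. Then $t^{-n}=\sum_e\ell_e(g\xi^{\ot e})$, where $e=O(n)$ and the $\ell_e$ are linear forms with coefficients in $\cO$. Integrating over $g$
replaces each $\ell_e$ by an invariant form whose coefficients are bounded by a polynomial in $n$. By the first fundamental theorem over $\mathbb{Z}$ \cite{DP}, an invariant
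multilinear form with coefficients in $\cO$ is an $\cO$-linear combination of complete contractions. So $|t|^{-n}$ grows at most polynomially, which is absurd.
\end{proof}

Let $B$ be a modular category, and put $\Delta=\sum d_i^2$. Encircling $Y$ by a loop colored with $\sum d_iX_i$ gives $\Delta\Pi_Y$ \cite[Section 3.1]{BK}.

\begin{lem}\label{modorder}
There is an order $\cB$ in $B$ whose objects are the formal direct sums of words in the $X_i$ and $X_i^*$, and which contains all colored ribbon tangles. In particular
$\Delta\Pi_Y\in\cB$.
\end{lem}

\begin{proof}
Choose bases in the spaces $W_{ij}^l=\Hom(X_l,X_i\ot X_j)$, and identify $(W_{ij}^l)^*$ with $\Hom(X_i\ot X_j,X_l)$ by the quantum trace. Consider ribbon graphs with simple colors and
trivalent vertices of these two kinds. Such graphs span all morphisms of $B$. A closed graph $\gamma$ with $\nu$ uncolored vertices defines a mixed tensor on the $W_{ij}^l$. Let
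$\xi_\gamma$ be this tensor multiplied by $\Delta^\nu$. It suffices to find a constant $C_1$ such that the coordinates of every $\xi_\gamma$ are bounded by $C_1^\nu$. We then let $\cB$ be the
$\cO$-span of the graphs whose vertices are colored by $t$ times a basis vector, for a fixed small $t$.

Contracting two vertices amounts to joining their legs and inserting $\Pi$ on the three strands. So, by Proposition \ref{links}, all complete contractions of the $\xi_\gamma$ lie in $\cO$.

Let $\cG=\prod GL(W_{ij}^l)$. Let $T\subset\cG$ be the central torus of the elements acting on $W_{ij}^l$ by $\lambda_i\lambda_j/\lambda_l$, for $\lambda\in(K^\times)^I$. It fixes every $\xi_\gamma$.
Choose a closed subgroup $\cG'$ with $\cG'T=\cG$ and $\cG'\cap T$ finite. Let $x_0$ be the collection of the associativity maps of $B$ and their inverses, regarded as tensors on the $W_{ij}^l$.

The orbit $\cG x_0$ is closed. Indeed, a point of its closure is an invertible solution of the pentagon equation, so it defines a semisimple monoidal category. Consider the entry of the associator of
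$X_i\ot X_i^*\ot X_i$ between the two channels passing through $\one$. Its product with the corresponding entry of the inverse is a $\cG$-invariant function, which is non-zero at $x_0$. So these entries are
non-zero on the closure, which means that the limit category is rigid. By Ocneanu rigidity \cite[Theorems 2.27, 2.28]{ENO}, the orbit of the limit point is open among the solutions of the pentagon equation. It
therefore meets $\cG x_0$.

The stabilizer of $x_0$, taken modulo $T$, consists of the classes of tensor structures on the identity functor. It is finite \cite[Theorem 2.31]{ENO}. Hence $g\mapsto gx_0$ is a finite morphism on $\cG'$, and a
bound for $gx_0$ gives a bound for $g^{\pm1}$.

Now apply Lemma \ref{git} to a given $\xi_\gamma$ together with the tensors of all colored tetrahedra. We may take the resulting $g$ in $\cG'$. Each block of $x_0$ is a fixed multiple of a tetrahedron tensor.
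So $gx_0$, and hence $g^{\pm1}$, is bounded independently of $\gamma$. Since $g\xi_\gamma$ has coordinates in $\cO$, we get the required bound.
\end{proof}

\begin{rem}\label{hook}
If $X_i$ is self-dual, we may also allow the hook $d_i\Pi_{X_i\ot X_i}$ in our graphs. A closed diagram with hooks and no vertices is, up to sign, a link invariant, and $T$ still fixes the $\xi_\gamma$. So $\cB$ can
be chosen to contain the hook.
\end{rem}

\begin{proof}[Proof of Proposition \ref{order}]
Every fusion category is the target of a dominant tensor functor from its sphericalization \cite[Remark 3.1, Proposition 5.14]{ENO}, which is a ribbon category when the given one is braided. Let $B'$ be $C$ if $C$ is
ribbon, the sphericalization of $C$ if $C$ is braided, the center $Z(C)$ if $C$ is spherical, and the sphericalization of $Z(C)$ in general. In each case $B'$ is a ribbon fusion category, with a dominant functor
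$F:B'\to C$ which lifts to a braided functor to $Z(C)$ and preserves the given structure. Apply Lemma \ref{modorder} to the modular category $Z(B')\supset B'$. Restricting, we get an order $\cB$ in $B'$ containing the
tangles and all $\Delta\Pi_Y$.

Let $A\in B'$ represent the functor $Y\mapsto\Hom(FY,\one)$, with universal element $\varepsilon:FA\to\one$. There are morphisms $\mu:A\ot A\to A$ and $\lambda:A\to\one$ such that $\varepsilon F(\mu)=\varepsilon\ot\varepsilon$
and $\varepsilon F(h)=\lambda h$ for all $h:\one\to A$. Choose $t\neq0$ with $t\mu,t\lambda\in\cB$. Let $\cA$ have the same objects as $\cB$, and let $\cA(Y,Z)$ be the $\cO$-span of the morphisms
\[
(FZ\ot(t\varepsilon)^{\ot n})\,F(g),\qquad g\in\cB(Y,Z\ot A^{\ot n}),\quad n\geq0.
\]
The half-braidings move $\varepsilon$ across any strand, so these modules are closed under composition and tensor product. They span all morphisms, by the universal property of $A$ and duality. If $Y=Z=\one$ and $n\geq1$, the
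displayed scalar is obtained from $g$ by applying $t\mu$ exactly $n-1$ times and then $t\lambda$. So it lies in $\cO$. Thus $\cA$ is an order satisfying a) and containing the structure isomorphisms.

The maps $\eta_Y=\Pi_{FY}$ form a natural endomorphism of $F$. Decomposing $Y$ into simple objects $X_i$ of $B'$ gives
\[
\eta_Y=\sum_id_i\,(\id\ot\mathrm{ev})\,\big(F(\Pi_{Y\ot X_i^*})\ot\eta_{X_i}\big)\,(\id\ot\mathrm{coev}).
\]
Only finitely many morphisms $\eta_{X_i}$ occur, so b) follows.
\end{proof}

\section{Maximal orders}\label{maximal}

By Zorn's lemma we enlarge $\cA$ to an order which is maximal among those with the same objects. Replacing each $\cA(Y,Z)$ by its closure gives an order, so these modules are finitely generated. Let $\|\cdot\|$ be the norm with
unit ball $\cA(Y,Z)$. It is submultiplicative for composition and tensor product, and the duality isomorphisms between Hom spaces are isometries. For $w:Y\to\one$ we put
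\[
\|w\|_*=\max\{|wy|:\ y\in\cA(\one,Y)\}\leq\|w\|.
\]

\begin{pro}\label{mult}
a) The maps $V(Y)\ot V(Z)\to V(Y\ot Z)$ are isometric.

b) For every $w:Y\to\one$, one has $\|w\|_*\geq|c_0|\,\|w\|$.
\end{pro}

\begin{proof}
Let $\cF$ be the family of linear maps
\[
V(Y_1)\ot\dots\ot V(Y_a)\to V(Z_1)\ot\dots\ot V(Z_b),\qquad a,b\geq0,
\]
which are restrictions of morphisms in $\cA(Y_1\ot\dots\ot Y_a,Z_1\ot\dots\ot Z_b)$. It is closed under composition and tensor product. By Proposition \ref{order} a) it contains the permutations of the factors. A complete contraction of
elements of $\cF$ is the trace of their tensor product followed by a permutation. It is thus a sum of eigenvalues of an endomorphism in $\cA$, and lies in $\cO$.

By Lemma \ref{git}, any finite part of $\cF$ preserves a system of full $\cO$-lattices $\Lambda_Y\subset V(Y)$. The cases $(a,b)=(0,1)$ and $(1,0)$ confine $\Lambda_Y$ between $\cA(\one,Y)$ and the dual of $\cA(Y,\one)$. Since $\cF$ is countably
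generated, (S) gives a system preserved by all of $\cF$.

Call a morphism $Y\to Z$ integral if the corresponding vector lies in $\Lambda_{Z\ot Y^*}$. Compositions and tensor products are computed from the product of two vectors by applying a morphism of $\cA$. So the integral morphisms form an order
containing $\cA$. By maximality $\Lambda_Y=\cA(\one,Y)$. The cases $(a,b)=(2,1)$ and $(0,2)$ now give a).

Let $(y_\beta)$ be an orthonormal basis of $V(Y)$, and $(y^\beta)$ the dual basis of $\Hom(Y,\one)$. Apply a) to the vector corresponding to $c_0\Pi_Y=c_0\sum y_\beta y^\beta$. This gives $\|c_0y^\beta\|\leq1$. Since $w=\sum(wy_\beta)y^\beta$, we obtain b).
\end{proof}

By duality, a) also holds for morphisms to $\one$. It gives $\|u\ot g\|=\|g\ot u\|=\|u\|\,\|g\|$ for $u:Z\to\one$ and any $g$.

Choose $c\neq0$ such that $|c|$ is the infimum of $\|w\|_*/\|w\|$ over all $Y$ and all non-zero $w:Y\to\one$. Set
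\[
J(Y)=\{w:Y\to\one\ :\ \|w\|_*\leq|c|\}\subset\cA(Y,\one).
\]
These modules are finitely generated and stable under precomposition, and $J$ contains elements of norm arbitrarily close to $1$. In the model to be constructed, $J$ consists of the morphisms which factor through a projective module.

\begin{lem}\label{lift}
Let $u_1,\dots,u_n\in\cA(Z,\one)$ be orthonormal, and let $w_1,\dots,w_n\in J(Y)$. Then there is $g\in\cA(Y,Z)$ with $u_jg=w_j$ for all $j$.
\end{lem}

\begin{proof}
By Proposition \ref{mult} a), the map $(y_j)\mapsto\sum u_j^*\ot y_j$ embeds $V(Y)^n$ isometrically in $V(Z^*\ot Y)$. The linear form $\sum w_jy_j$ on its image has norm at most $|c|$. Extend it to $V(Z^*\ot Y)$ with the same norm. The extension is an element of
$J(Z^*\ot Y)$. The corresponding morphism $g\in\cA(Y,Z)$ satisfies $u_jgy=w_jy$ for all $y\in V(Y)$, so $u_jg=w_j$.
\end{proof}

The next lemma says that $J$ is large.

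\begin{lem}\label{dense}
For every non-zero $t\in\m$, there are an object $Z\neq0$ and orthonormal $u_1,\dots,u_n\in\cA(Z,\one)$ such that $tu_j\in J(Z)$ and $n\geq\FP(Z)/(2\FP(C))$.
\end{lem}

\begin{proof}
Put $\eta=v(t)/(6\FP(C))$. Choose $w=t_1u\in J(Y_0)$ with $\|u\|=1$ and $v(t_1)<\eta$. Choose $k\geq1$ with $v(c)<k\eta$. Since $\|u^{\ot k}\|=1$, there is $g\in\cA(\one,Y_0^{\ot k})$ with $u^{\ot k}g=c$. Put $\gamma=w^{\ot k}g=t_1^kc$.

On $Y=\bigoplus_{j=0}^{k-1}Y_0^{\ot j}$, let $a_0$ be the endomorphism with components
\[
\id\ot w:Y_0^{\ot j}\to Y_0^{\ot(j-1)}\quad(j\geq1),\qquad(\id\ot w)g:\one\to Y_0^{\ot(k-1)}.
\]
Then $a_0^k$ acts by $\gamma$ on the summand $\one$. So $a_0$ has an eigenvalue of valuation less than $2\eta$. Let $\theta>0$ be the proportion of $\FP(Y)$ carried by the corresponding generalized eigenobject.

On $Z_0=Y^{\ot N}$, consider
\[
a=b_0\gamma\id+\sum_{j=1}^Nb_j\,Y^{\ot(j-1)}\ot a_0\ot Y^{\ot(N-j)},\qquad b_j\in\cO.
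\]
On a tensor product of generalized eigenobjects of $a_0$, with eigenvalues $\lambda_1,\dots,\lambda_N$, the only eigenvalue of $a$ is $b_0\gamma+\sum b_j\lambda_j$. The residue field is infinite. So for general $b_j$, each of these finitely many numbers has valuation
$\min(v(\gamma),v(\lambda_1),\dots,v(\lambda_N))$. If $Z_0^\lambda$ are the generalized eigenobjects of $a$, then for large $N$
\[
\sum_\lambda v(\lambda)\FP(Z_0^\lambda)\leq\big(2\eta+(1-\theta)^Nv(\gamma)\big)\FP(Z_0)\leq3\eta\FP(Z_0).
\]

Let $Z=Z_0^*\ot Z_0$, so that $\cA(Z,\one)\cong\cA(Z_0,Z_0)$. Precomposition with $Z_0^*\ot a$ maps this module into $J(Z)$. Indeed, each term contains $w$ or $\gamma$, which can be moved to the outside of the diagram. By (\ref{fp}), the rank $r$ of the module is at least
$\FP(Z)/\FP(C)$, and the determinant of this map has valuation at most $3\eta\FP(Z)\leq rv(t)/2$. Hence at least half of the elementary divisors of $J(Z)$ in $\cA(Z,\one)$ divide $t$.
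\end{proof}

\section{The projective cover of the unit object}\label{cover}

\subsection{Completion.}
We adjoin to $\cA$ its approximate direct summands. An object of $\hA$ is an object $M\in C$ with a sequence of morphisms $x_k:Z_k\to M$ and $s_k:M\to Z_k$, where $Z_k\in\cA$, such that
\[
x_ks_k=\id_M,\qquad\limsup_{k,l\to\infty}\|s_lx_k\|\leq1.
\]
For $f:M\to M'$, put $\|f\|=\lim\|s'_kfx_k\|$. The identity $s'_lfx_l=(s'_lx'_k)(s'_kfx_k)(s_kx_l)$ shows that the ratio of the $k$th and $l$th norms tends to $1$, uniformly in $f$. So the limit is a norm. The morphisms of $\hA$ are those of norm at most $1$.

Sums, products and duals are taken term by term. The image of an idempotent of $\hA$ is again an object of $\hA$. Thus $\hA$ is an idempotent complete order with finitely generated Hom modules, and it contains $\cA$ as a full subcategory. Since $\cO$ is henselian, it is a Krull-Schmidt category.

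Proposition \ref{mult} a) and the inequality $\|w\|_*\geq|c|\,\|w\|$ pass to the limit. Hence Lemma \ref{lift} holds in $\hA$, with $J$ defined by the same formula. A braiding or pivotal structure contained in $\cA$ extends to $\hA$ by naturality.

\begin{thm}\label{proj}
There exist $P\in\hA$ and $\ep\in J(P)$ of norm $1$ such that every $e\in\hA(P,P)$ with $\ep e=0$ lies in the Jacobson radical of $\hA(P,P)$.
\end{thm}

\begin{cor}\label{epi}
If $u_1,\dots,u_n\in\hA(Z,\one)$ are orthonormal, then the morphisms $(u_j\ot P)_j:Z\ot P\to P^n$ and $(P\ot u_j)_j:P\ot Z\to P^n$ are split epimorphisms of $\hA$.
\end{cor}

\begin{proof}
The $u_j\ot\ep$ are orthonormal. Lemma \ref{lift} gives $g_j\in\hA(P,Z\ot P)$ with $\ep\,(u_i\ot P)g_j=\delta_{ij}\ep$. The matrix with entries $(u_i\ot P)g_j$ is then the identity modulo the radical, so it is invertible. The second case is symmetric.
\end{proof}

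\subsection{Covers.}
A \emph{sieve} $L$ on $Y\in\cA$ is a family of finitely generated submodules $L(Z)\subset\cA(Z,Y)$, for $Z\in\cA$, which is stable under precomposition. Sieves are closed under finite sums, intersections, images and inverse images. There is a unique subobject $M\subset Y$ in $C$ such that $L(Z)$ spans $\Hom(Z,M)$ for
all $Z$. We call it the \emph{support} of $L$.

A \emph{cover} is a sieve $L$ on $Y$ together with $\ep\in\cA(Y,\one)$ such that $\ep L\supset J$. For example, $J$ itself is a cover. Every cover contains a minimal one. Indeed, for a chain of covers $L_\alpha$ and $w\in J(Z)$, the cosets $\{x\in L_\alpha(Z):\ep x=w\}$ have a common point by \ref{field}, so Zorn's lemma
applies. A minimal cover satisfies $\ep L=J$.

\begin{lem}\label{essential}
Let $L$ be a minimal cover with support $M$, and write $\ep^n:L^n\to J^n$ for the map induced by $\ep$. There is $t\in\m$, $t\neq0$, with the following property. For every $n$, every subsieve $N\subset L^n$ with $\ep^nN\supset tJ^n$ has support $M^n$.
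\end{lem}

\begin{proof}
We first show that $\ep^nN=J^n$ implies $N=L^n$. Let $L_j$ be the $j$th copy of $L$, and $H_j$ the kernel of $\ep$ on it. If a subsieve $N'$ satisfies $N'+H_j=L^n$, then $(N'\cap L_j)+H_j=L_j$. By minimality $L_j\subset N'$, so $N'=L^n$. Now remove the $H_j$ one at a time from the equality $N+H_1+\dots+H_n=L^n$.

Suppose that the lemma fails for $t$. Then there is a non-zero morphism $\Phi=(\phi_1,\dots,\phi_n):M^n\to X$ with $\ep^n(L^n\cap\ker\Phi)\supset tJ^n$. Let $m=\dim\Hom(M,X)$. Acting by $GL_n(\cO)$, we may assume that $\phi_j=0$ for $j>m$. After dropping or adding copies of $L$, we may assume that $n=m$.

If the lemma fails for all $t$, we get such morphisms $\Phi_k:M^m\to X$ for a sequence $t_k$ with $|t_k|\to1$. Fix a basis of $\Hom(M^m,X)$. After scaling and passing to a subsequence, the coordinates of $\Phi_k$ lie in $\cO$ and a fixed one equals $1$. Consider the system whose unknowns are a morphism $\Phi$ normalized in
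this way and, for each $Z$ and each member $w$ of a basis of $J(Z)^m$, an element
\[
x\in L(Z)^m\quad\text{with}\quad\Phi x=0,\quad\ep^mx=w.
\]
The $k$th morphism gives a solution with $L$ replaced by $t_k^{-1}L$. By (S) there is an exact solution. The first paragraph then gives $L^m\subset\ker\Phi$, contradicting $\Phi\neq0$.
\end{proof}

\begin{lem}\label{bound}
The support $M$ of a minimal cover satisfies $\FP(M)\leq2\FP(C)$.
\end{lem}

\begin{proof}
Take $t$ from Lemma \ref{essential}, and then $Z,u_1,\dots,u_n$ from Lemma \ref{dense}. Choose $x_j\in L(Z)$ with $\ep x_j=tu_j$. Let $N\subset L^n$ be the sieve generated by $x=(x_j)$. By Lemma \ref{lift}, $\ep^nN\supset tJ^n$. So $x:Z\to M^n$ is an epimorphism in $C$, and $n\FP(M)\leq\FP(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
By Lemma \ref{bound}, the supports of minimal covers fall into finitely many isomorphism classes. Choose a minimal cover $(L,\ep)$, on an object $Y$, for which $\FP(M)$ is largest. We regard $\ep$ as a morphism $M\to\one$.

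Let $u\in\cA(Z,\one)$ have norm $1$. The pairs $(x,z)$ with $x\in L$, $z\in\cA(-,Z)$ and $\ep x=uz$ form a sieve on $Y\oplus Z$. By Lemma \ref{lift} it is a cover, with respect to $(x,z)\mapsto\ep x$. Let $L'$ be a minimal cover inside it. The first projection maps $L'$ onto $L$, since $L$ is minimal. By the choice of $L$, it is an
isomorphism on supports, and hence $L'\cong L$. The second projection therefore gives
\begin{equation}\label{section}
s_u:M\to Z\quad\text{with}\quad s_uL\subset\cA(-,Z),\quad us_u=\ep.
\end{equation}

Let $E=\{e\in\End(M):eL\subset L\}$. This algebra is closed, and it is bounded because it preserves $L(X)$. So it is free of finite rank over $\cO$. Let $\n$ be the right ideal of those $e$ with $\ep e=0$. For $e\in\n$, the sieve $(1+e)L$ is a cover, so it equals $L$ and $1+e$ is invertible in $E$. Thus $\n$ lies in the Jacobson radical,
and its image in $E/\m E$ is nilpotent. Since $\n$ is finitely generated over $\cO$, we have $\n^N\subset t_0E$ for some $N\geq1$ and some non-zero $t_0\in\m$.

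Choose $x_k\in L(Z_k)$ with $\ep x_k=t_ku_k$, where $\|u_k\|=1$, $|t_k|\to1$ and $Nv(t_k)<v(t_0)$. By (\ref{section}), $x_ks_{u_k}=t_k+e_k$ with $e_k\in\n$. The geometric series for $(t_k+e_k)^{-1}$ converges to an element of $t_k^{-N}E$. Put $s_k=s_{u_k}(t_k+e_k)^{-1}$. Then
\[
x_ks_k=\id_M,\qquad s_kL\subset t_k^{-N}\cA(-,Z_k).
\]
In particular $\|s_lx_k\|\leq|t_l|^{-N}$, so these data define an object $P$ of $\hA$.

We have $\hA(Z,P)=L(Z)$ for $Z\in\cA$. One inclusion follows from the last display. The other follows from $f=x_k(s_kf)$, because $L(Z)$ is closed. Consequently $\hA(P,P)=E$. Finally $\|\ep\|=\lim|t_k|=1$, and $\ep L(\one)=J(\one)=c\,\cO$ shows that $\ep\in J(P)$.
\end{proof}

\section{Construction of the model}\label{construction}

Let $\overline{\cA}=\hA/\m\hA$. It is a Krull-Schmidt category with finite dimensional Hom spaces, and it has the same indecomposable objects as $\hA$. Each of its morphisms $f$ is isomorphic to $\id_W\oplus f'$, with $f'$ in the radical of the category. The object $W$ is determined by $f$ up to isomorphism, since it is the image of $f$
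modulo the radical. We put $r(f)=\FP(W)$, and say that $f$ is \emph{split} if $f'=0$. Equivalently, $fhf=f$ for some $h$.

\begin{pro}\label{split}
For every morphism $f$ of $\overline{\cA}$, the morphisms $f\ot P$ and $P\ot f$ are split.
\end{pro}

\begin{proof}
By symmetry it is enough to treat $f\ot P$. For $Z\neq0$, put $\rho(Z)=r(f\ot Z)/\FP(Z)$. This function is bounded; let $\rho^*$ be its supremum. Its value on a direct sum is the mean of its values on the summands, weighted by $\FP$. Moreover $\rho(Z\ot Y)\geq\rho(Z)$.

By Corollary \ref{epi}, the object $Z\ot{}^*Z\ot P$ has a direct summand $P^n$ with $n=\dim\End(Z)$. By (\ref{fp}), this summand has weight at least $\kappa=1/\FP(C)$. Hence
\[
\rho(Z)\leq\rho(Z\ot{}^*Z\ot P)\leq\kappa\rho(P)+(1-\kappa)\rho^*.
\]
Taking the supremum over $Z$ gives $\rho(P)=\rho^*$.

Write $f\ot P\cong\id_W\oplus f'$, with $f':Y_1\to Y_2$ in the radical. Since $\rho(P\ot Y)\leq\rho(P)$, the morphism $f'\ot Y$ is in the radical for every $Y$. Suppose that $f'\neq0$. Then $u=\mathrm{ev}\,(f'\ot{}^*Y_2)$ is a non-zero morphism to $\one$. By Corollary \ref{epi}, $u\ot P$ is a split epimorphism onto $P$. But it factors through
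$f'\ot{}^*Y_2\ot P$, which is in the radical. This is a contradiction.
\end{proof}

Let $\cP\subset\hA$ be the full subcategory of direct summands of finite sums of objects $Y\ot P\ot Y'$. It is a two-sided ideal. It is closed under duals, because $Q^*$ is a summand of $Q^*\ot Q\ot Q^*$, and likewise for ${}^*Q$.

\begin{lem}\label{finite}
Let $Q\in\cP$.

a) For every morphism $f$ of $\overline{\cA}$, the morphisms $f\ot Q$ and $Q\ot f$ are split.

b) The morphisms $Q\ot\ep$ and $\ep\ot Q$ are split epimorphisms of $\hA$.

c) If $Q$ is indecomposable, it is a summand of $X\ot P$.
\end{lem}

\begin{proof}
Split morphisms are stable under tensoring with objects, and under taking direct sums and summands. So a) follows from Proposition \ref{split}.

In $\overline{\cA}$ the split morphism $Q\ot\ep$ has a cokernel $g$. Then $g\ot\ep=0$, so $g=0$ by Proposition \ref{mult} a). Thus $Q\ot\ep$ is a split epimorphism modulo $\m$, and so in $\hA$. The case of $\ep\ot Q$ is the same. This proves b).

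For c), work in $\overline{\cA}$. Since $X$ contains all simple objects of $C$, there is a non-zero $f:Q\to X$. Choose a section $\sigma$ of $Q\ot\ep$, and $h$ with $(f\ot P)h(f\ot P)=f\ot P$. Put $e=(Q\ot\ep)h(f\ot P)\sigma$. Then
\[
fe=(X\ot\ep)(f\ot P)h(f\ot P)\sigma=(X\ot\ep)(f\ot P)\sigma=f.
\]
So $e$ is not nilpotent, and is therefore an automorphism of $Q$. It factors through $X\ot P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $G=X\ot P$ and $\Gamma=\hA(G,G)^{\mathrm{op}}$. By Lemma \ref{finite} c), the functor $H=\hA(G,-)$ identifies $\cP$ with the category of projective modules in $\Gamma$-mod. The product of $\cP$ and its associativity constraint extend to $\Gamma$-mod by right exactness. The object $G$ contains all simple objects of $C$, so
$(K\ot_\cO\Gamma)\text{-mod}\simeq C$, compatibly with the products.

Next we find the unit. Consider the complex
\begin{equation}\label{unit}
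P\ot P\xrightarrow{\ \ep\ot P-P\ot\ep\ }P\xrightarrow{\ \ep\ }\one\longrightarrow0.
\end{equation}
Let $Q\in\cP$, and let $\sigma$ be a section of $Q\ot\ep$. If $d$ is the first map of (\ref{unit}), then $(Q\ot d)(\sigma\ot P)=\id-\sigma(Q\ot\ep)$. So (\ref{unit}) becomes split exact after tensoring with $Q$ on the left, and similarly on the right. Taking for $Q$ a dual of $G$, we see that $H$ sends (\ref{unit}) to a presentation of the lattice $H(\one)$.
Tensoring this presentation with $Q$ gives natural isomorphisms $Q\ot H(\one)\cong Q\cong H(\one)\ot Q$, which extend to all modules. On projective modules they are the unit constraints of $C$, so they satisfy the triangle axiom.

We check the conditions of Lemma \ref{criterion}. The duals of $G$ lie in $\cP$, and $H$ carries their evaluation and coevaluation maps to $\Gamma$-mod. This gives i). A non-zero element of $\overline{H(\one)}$ is represented by some $u:G\to\one$ of norm $1$. By Lemma \ref{lift}, $\ep$ factors through $u$. Since $H(\ep)$ is onto, $u$ generates $H(\one)$. This
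gives ii). Every $\bG$-module $T$ is the cokernel of a morphism $f$ between reductions of objects of $\cP$. Then $T\ot G$ and $G\ot T$ are the cokernels of $f\ot G$ and $G\ot f$. They are projective by Lemma \ref{finite} a). This gives iii).

If $C$ is braided, spherical or ribbon, the structure isomorphisms belong to $\hA$. They are therefore isomorphisms between projective modules. They extend by naturality to all lattices and to $\bC$, since these have projective presentations. Finally, by \ref{field} the model over $\cO$ gives one over $R$.
\end{proof}

\section{Decomposition numbers, quasi-Hopf orders and the BMW case}

Fix a model of $C$ over $R$, and let $X_i$ be the simple objects of $C$. The ring $R$ is henselian, so the projective cover of a simple object $S\in\bC$ lifts to a projective lattice $P_S$. Let $D_{iS}$ be the multiplicity of $X_i$ in $\Qb\ot_RP_S$.

\begin{cor}\label{brauer}
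a) For any lattice in $X_i$, the multiplicity of $S$ in its reduction is $D_{iS}$. The Cartan matrix of $\bC$ is $D^TD$. The map $[X_i]\mapsto\sum_SD_{iS}[S]$ is a homomorphism of Grothendieck rings preserving $\FP$, and $\FP(\bC)=\FP(C)$.

b) If $C$ is spherical and its global dimension is a unit of $R$, then every spherical model has a semisimple reduction, with the same fusion rules as $C$.
\end{cor}

\begin{proof}
For a lattice $M$, the multiplicity of $S$ in $\overline{M}$ is the rank of $\Hom(P_S,M)$. This gives the first two statements. Reduction is monoidal, so we get a ring homomorphism. It preserves $\FP$, which is the only character that is positive on simple objects. Hence
\[
\FP(\bC)=\sum_S\FP(S)\FP(\overline{P}_S)=\sum_i\FP(X_i)\sum_SD_{iS}\FP(S)=\FP(C).
\]
The same computation with quantum dimensions shows that $\sum_i(\dim X_i)^2$ reduces to $\sum_S\dim S\cdot\dim\overline{P}_S$. Under the hypothesis of b), some projective $Q\in\bC$ therefore has non-zero dimension. Then $\one$ is a summand of $Q\ot Q^*$. So $\one$ is projective and $\bC$ is semisimple. It follows that $\Gamma$ is a product of matrix algebras
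over $R$, and that $D$ is a permutation matrix.
\end{proof}

The obstruction found in \cite{CM} disappears once a non-trivial associator is allowed.

\begin{cor}\label{hopf}
Every semisimple Hopf or quasi-Hopf algebra over $\Qb$ is twist equivalent to $\Qb\ot_R\Gamma$, for some quasi-Hopf algebra $\Gamma$ which is free of finite rank over $R$.
\end{cor}

\begin{proof}
Take a model of its category of representations. The sums $\sum_SD_{iS}\FP(S)$ are integers. Every Galois conjugate of $\FP(S)$ has complex modulus at most $\FP(S)$, so each $\FP(S)$ is rational, and hence an integer. Replace $\Gamma$ by a Morita equivalent algebra for which the vector space dimension of $S$ is $\FP(S)$. Let $U$ be the forgetful functor to $R$-modules.

The functor $U(M\ot N)$ is given by a right module over $\Gamma\ot_R\Gamma$ which is free over $R$. Its reduction is projective, since the product of $\bC$ is exact in each variable. That reduction is free of rank one, since $\dim(S\ot S')=\dim S\dim S'$ as vector spaces. By Nakayama's lemma the module itself is free of rank one. So $U(M\ot N)\cong U(M)\ot_RU(N)$ naturally.
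In the same way $U(M^*)\cong U(M)^*$ on lattices.

The natural endomorphisms of $U$ and of its tensor powers form $\Gamma$ and its tensor powers. Hence the reconstruction of \cite[Sections 5.12--5.14]{EGNO} produces a coproduct, an associator and an antipode over $R$. Over $\Qb$ we get two quasi-Hopf algebras with equivalent tensor categories of representations, and these differ by a twist.
\end{proof}

We end with the BMW category, with parameters $\alpha$ and $s$ as in \cite{BB1}. Take them to be roots of unity, with $s^2\neq1$, such that the idempotent completion modulo negligible morphisms is a fusion category $C$. Series of such parameters are given in \cite{TW,BB2}. Theorem \ref{main} gives a ribbon model of $C$ at every prime, including those at which the idempotents
of \cite{BB1} have poles.

\begin{cor}\label{bmw}
If the order of $s^2$ is a power of $p$, then $C$ has a ribbon model whose reduction is a finite symmetric tensor category over $\overline{\mathbb{F}}_p$, of Frobenius-Perron dimension $\FP(C)$.
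\end{cor}

\begin{proof}
Let $Y$ be the generating object. By Remark \ref{hook}, we can choose the order of Proposition \ref{order} to contain the hook $h$ on $Y\ot Y$. Keep only the direct sums of words in $Y$ and $Y^*$. They still form an order with the properties of that proposition, and we run the construction with it.

By the Kauffman relation, a crossing and its inverse differ by $(s-s^{-1})(\id-h)$. So every double braiding $\beta$ of $\cA$ satisfies $\|\beta-\id\|\leq|s-s^{-1}|<1$. The same inequality holds in $\hA$, by passing to the limit. In particular the double braiding of $G\ot G$ is the identity modulo $\m$, so $\bC$ is symmetric. This is one more first order condition, and it is
preserved in the descent to $R$.
\end{proof}

\begin{note}
Our construction is not explicit. It would be interesting to have skein formulas for the projective objects $P_S$ of the BMW models, and to compute the matrices $D$.
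\end{note}

\end{document}
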